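# Quiver schemes are reduced, and the structure of all moduli spaces of sheaves on a K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Nakajima quiver scheme over $\mathbb C$ is reduced, hence normal, with no hypothesis on the moment map. We use this to determine the moduli space of semistable objects on a projective K3 surface for every Mukai vector and every polarization, or every stability condition in Bridgeland's component. It is always a normal irreducible projective symplectic variety. We decide when it contains a stable object and when it has a projective symplectic resolution. We also prove that the Hilbert scheme of points on a surface with Du Val singularities is reduced, answering a question of Jelisiejew.

## 1. Introduction

We work over $\mathbb C$. All fibres, quotients and moduli spaces carry their natural scheme structure.

### 1.1. Previous results

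Onishi and Yoshioka [OY] studied two-dimensional moduli spaces of twisted semistable sheaves on a K3 surface for a non-generic polarization. They proved that these schemes are normal, with rational double points governed by affine root systems. We ask what happens in any dimension and for any stability condition.

For *generic* stability the answer is known, by work of Mukai, O'Grady, Yoshioka, Kaledin–Lehn–Sorger [KLS] and Bayer–Macrì [BM1]. Bayer and Macrì also classified the totally semistable walls, along which all stable objects disappear [BM2, Theorem 5.7].

For non-generic stability, the best general result is due to Arbarello and Saccà [AS, §5]. The moduli space is normal and irreducible if $v^2>0$ and the stability condition lies on no totally semistable wall. In general they obtain normality only for the underlying reduced space. Projectivity for non-generic stability conditions is recorded as unknown in [MS].

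By formality [BZ, BMM, Da, AS], these spaces are étale locally *quiver schemes* $\mu_\alpha^{-1}(0)/\!/G_\alpha$. Crawley-Boevey proved that the underlying reduced scheme of a quiver scheme is normal [CB3]. Reducedness itself was left open in [CB2]. It is known in these cases:

- when a simple representation exists [CB1], or a stable one [BS];
- for the framed extended Dynkin quivers treated by Gan and Ginzburg [GG];
- most generally, when the moment map is flat, by Zhou [Zh], who records the general case as unknown.

For other reductive groups, Hamiltonian reductions can be non-reduced even when the moment map is flat; see [Zh, §1].

### 1.2. New results

**Theorem A.** *For every finite quiver, every dimension vector $\alpha$, and all parameters $\lambda,\theta$, the scheme $\mu_\alpha^{-1}(\lambda)/\!/_\theta\, G_\alpha$ is reduced and normal.*

This includes framed quiver varieties, by the usual device of adding a vertex. It implies normality of every moduli space étale locally modelled on quiver schemes. Examples are the moduli spaces in 2-Calabi–Yau categories considered in [Da], and the Bridgeland moduli spaces in Kuznetsov components of cubic fourfolds considered in [AS].

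Now let $X$ be a projective K3 surface, and let $\sigma=(Z,\mathcal P)$ be *any* point of Bridgeland's component $\operatorname{Stab}^\dagger(X)$. Fix a phase $\phi$. Let $M(v)=M_\sigma(v)$ be the good moduli space of $\sigma$-semistable objects of phase $\phi$ and Mukai vector $v$. It is a proper algebraic space [AHH, BL+]. By the large volume limit [Br, §14; To, §6; MYY], these spaces include the Gieseker and twisted Gieseker moduli schemes for all ample polarizations.

Put $\ell=e^{-i\pi\phi}Z$ and
$$\Lambda=\{u\in H^*_{\rm alg}(X,\mathbb Z):\ell(u)\in\mathbb R\},\qquad \Delta^+=\{u\in\Lambda: u^2\ge-2,\ \ell(u)>0\}.$$
We use the following numerical notions.

- A class is *effective* if it is a possibly empty sum of elements of $\Delta^+$.
- A class $w$ is *nef* if it is effective and $\langle w,u\rangle\ge0$ for all $u\in\Delta^+$.
- A *simple root* is a class $s\in\Delta^+$ with $s^2=-2$ that is not a sum of two or more elements of $\Delta^+$.

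**Theorem B.** *The space $M(v)$ is nonempty if and only if $v$ is effective. In that case it is a normal irreducible projective variety with symplectic singularities.*

*More precisely, replace $v$ by $v-s$ as long as some simple root $s$ has $\langle v,s\rangle<0$. This process ends in a nef class $w$ that is independent of the choices, and $M(v)\cong M(w)$. Exactly one of the following holds.*

**(a)** *$w=0$, and $M(w)$ is a reduced point.*

**(b)** *$w=nf$ with $n\geq1$ and $f$ nef, primitive and isotropic. Then $M(f)$ is a K3 surface with at most Du Val singularities, and $M(w)\cong\operatorname{Sym}^nM(f)$.*

**(c)** *$w^2>0$, and $w$ has pairing $1$ with some isotropic class in $\Lambda$. Then $w=s+nf$, where $s$ is a simple root, $f$ is nef, primitive and isotropic, and $n=w^2/2+1$. Again $M(w)\cong\operatorname{Sym}^nM(f)$.*

**(d)** *$w^2>0$, and there is no such isotropic class. Then stable objects are dense in $M(w)$, and $\dim M(w)=w^2+2$.*

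*A $\sigma$-stable object of class $v$ and phase $\phi$ exists if and only if $v$ is a simple root, a nef primitive isotropic class, or a nef class of type* (d).

*The variety $M(v)$ fails to have a projective symplectic resolution exactly when $w$ has type* (d) *and $w=mw_0$ with $w_0$ primitive, $m\ge2$ and $(m,w_0^2)\ne(2,2)$.*

Case (b) with $n=1$ is the setting of [OY]. When $v=w$ has type (d), normality and irreducibility are essentially the result of [AS]. The two numerical obstructions to stability are those found at a general point of a wall in [BM2]. What is new is reducedness, irreducibility, projectivity and the classification for *all* pairs $(\sigma,v)$.

Our last result concerns a surface $S$ with Du Val singularities. Jelisiejew asked whether $\operatorname{Hilb}^n(S)$ is reduced [Je, Problem XIII]. Building on [CGGS], Craw and Yamagishi [CY] proved this for $n\le7$. For all $n$, they showed that the underlying reduced scheme is a normal variety with canonical singularities.

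**Theorem C.** *Let $S$ be a connected quasi-projective surface with Du Val singularities. Then $\operatorname{Hilb}^n(S)$ is reduced for every $n$. Hence it is a normal irreducible variety of dimension $2n$ with canonical singularities. For a finite subgroup $\Gamma\subset \mathrm{SL}_2(\mathbb C)$, the scheme $\operatorname{Hilb}^n(\mathbb C^2/\Gamma)$ is isomorphic to a quiver scheme.*

The main tool is Lemma 2.1, which changes the dimension vector without changing the quotient scheme. For Theorem A we use it to decrease the dimension vector until it lies in the fundamental region. For Theorem C we use it to increase the dimension vector until the relations of classical invariant theory disappear.

## 2. Quiver schemes

### 2.1. Notation and quoted results

Let $Q$ be a finite quiver with vertex set $I$; loops are allowed. Its double $\overline Q$ has an opposite arrow $a^*$ for each arrow $a$. For $\alpha\in\mathbb N^I$ put $V_i=\mathbb C^{\alpha_i}$ and $G_\alpha=\prod_i \mathrm{GL}(V_i)$. The moment map $\mu_\alpha$ on $\operatorname{Rep}(\overline Q,\alpha)$ has components
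$$\mu_i=\sum_{a\in Q,\ h(a)=i}aa^*-\sum_{a\in Q,\ t(a)=i}a^*a .$$
Write
$$N_Q(\alpha)=\mu_\alpha^{-1}(0)/\!/G_\alpha,\qquad \Pi=\mathbb C\overline Q/(\mu_i:i\in I).$$
Up to isomorphism these do not depend on the orientation. The symmetric form on $\mathbb Z^I$ is
$$(\alpha,\beta)=2\sum_i\alpha_i\beta_i-\sum_{a\in\overline Q}\alpha_{h(a)}\beta_{t(a)},$$
and $\epsilon_i$ denotes a coordinate vector.

Extended Dynkin quivers include the quiver with one vertex and one loop. Their minimal positive imaginary root is denoted $\delta$. A vertex $k$ is *extending* if $\delta_k=1$.

We use three known results.

**(Q1)** [CB1, Theorems 1.2 and 8.1.] Suppose that $Q$ is connected, and that $\alpha_i>0$ and $(\alpha,\epsilon_i)\le0$ for all $i$. Then one of the following holds.

- **(0)** The scheme $\mu_\alpha^{-1}(0)$ is reduced and irreducible, and its general point is a simple representation.
- **(I)** $Q$ is extended Dynkin and $\alpha=m\delta$ with $m\ge2$.
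- **(II)** $I=J\sqcup K$, and exactly one arrow joins $J$ to $K$. Its ends $j\in J$ and $k\in K$ satisfy $\alpha_j=\alpha_k=1$.
- **(III)** $I=J\sqcup K$, and exactly one arrow joins $J$ to $K$, with ends $j\in J$ and $k\in K$. Here $\alpha_j=1$, the quiver $Q|_K$ is extended Dynkin with extending vertex $k$, and $\alpha|_K=m\delta$ with $m\ge2$.

**(Q2)** The completed local ring of $\mu_\alpha^{-1}(\lambda)/\!/_\theta\,G_\alpha$ at any closed point is isomorphic to that of some $N_{Q'}(\alpha')$ at $0$. This is [CB3, §4; BS, §3], in the scheme-theoretic form stated in [Zh, §2]. Moreover $N_{Q'}(\alpha')_{\rm red}$ is normal [CB3, Theorem 1.1].

**(Q3)** [DS.] For vector spaces $V,W,V'$, the scheme of complexes
$$\{(a,b)\in\operatorname{Hom}(V,W)\times\operatorname{Hom}(W,V'):ba=0\}$$
is reduced. There is no restriction on the dimensions.

### 2.2. Removing a vertex simple

For the underlying reduced quiver varieties, the following statement is due to Maffei; see [CB2, Lemma 2.3]. We prove it for schemes by taking the quotient at one vertex first.

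**Lemma 2.1.** *Suppose $(\alpha,\epsilon_i)>0$. Adding the one-dimensional representation at $i$ induces an isomorphism of schemes*
$$\mu_{\alpha-\epsilon_i}^{-1}(0)/\!/\mathrm{GL}_{\alpha_i-1}\ \xrightarrow{\ \sim\ }\ \mu_\alpha^{-1}(0)/\!/\mathrm{GL}_{\alpha_i},$$
*equivariant for $\prod_{j\ne i}\mathrm{GL}(V_j)$. In particular $N_Q(\alpha-\epsilon_i)\cong N_Q(\alpha)$.*

*Proof.* The hypothesis implies that there is no loop at $i$. Put
$$W=\bigoplus_{c\in\overline Q,\ t(c)=i}V_{h(c)}.$$
The hypothesis then says that $2\alpha_i>\dim W$.

Keep the $V_j$ with $j\ne i$ fixed, and let $k=\dim V_i$ vary. With suitable signs, the arrows at $i$ assemble into maps $a:V_i\to W$ and $b:W\to V_i$ with $\mu_i=ba$. Let $T$ be the affine space of the remaining arrows, and put
$$Z_k=\{(a,b):ba=0\}/\!/\mathrm{GL}_k .$$
By the first fundamental theorem of invariant theory, $(a,b)\mapsto ab$ embeds $Z_k$ as a closed subscheme of $\operatorname{End}W$. By (Q3), $Z_k$ is reduced. Its points are the square-zero endomorphisms of rank at most $k$, since any such endomorphism can be factored through its image.

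Every square-zero endomorphism of $W$ has rank at most $\frac12\dim W<\alpha_i$. Hence
$$Z_{\alpha_i-1}=Z_{\alpha_i}$$
as closed subschemes of $\operatorname{End}W$.

For $j\ne i$, the arrows at $i$ enter $\mu_j$ only through $ab$. Thus $\mu_j$ is pulled back from a map $\bar\mu_j:\operatorname{End}W\times T\to\operatorname{End}V_j$ that does not depend on $k$. The entries of $\mu_j$ are $\mathrm{GL}_k$-invariant. By the Reynolds operator, dividing by the ideal they generate commutes with taking $\mathrm{GL}_k$-invariants.

So the two schemes in the statement are the zero schemes of $(\bar\mu_j)_{j\ne i}$ in $Z_{\alpha_i-1}\times T$ and in $Z_{\alpha_i}\times T$. They coincide. Finally, adding the one-dimensional representation at $i$ changes neither $ab$ nor the point of $T$. ∎

### 2.3. Extended Dynkin quivers

The results of this subsection are known; see [GG] and [CY, §3]. We give short proofs because the formulas are needed in §4.

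Let $Q$ be extended Dynkin with extending vertex $0$, and let $\Gamma\subset\mathrm{SL}_2(\mathbb C)$ be the corresponding group. Put
$$F=\mathbb C\langle x,y\rangle\rtimes\Gamma,\qquad D=\mathbb C[x,y]\rtimes\Gamma,\qquad R=\mathbb C[x,y]^\Gamma .$$
A subscript $+$ denotes the part of positive degree.

We use the McKay correspondence as in [CBH, §3]. There are primitive idempotents $e_i\in\mathbb C\Gamma$, one for each irreducible representation, with $e_0=|\Gamma|^{-1}\sum_\gamma\gamma$. For $e=\sum e_i$ there is a graded isomorphism $\mathbb C\overline Q\cong eFe$ that takes $\mu_i$ to a nonzero multiple of $e_i(xy-yx)$. Hence $\Pi\cong eDe$ and $e_0\Pi e_0=Re_0\cong R$. Representations of $\overline Q$ of dimension $n\delta$ correspond to $F$-module structures on the $\Gamma$-module $V=\mathbb C\Gamma^{\oplus n}$, with $V_i=e_iV$.

Define a graded linear map
$$\tau:D\to R,\qquad \tau\Big(\sum_\gamma a_\gamma\gamma\Big)=\sum_{g\in\Gamma}g(a_1).$$

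**Lemma 2.2.** *The map $\tau$ vanishes on commutators, and $\tau(re_0)=r$ for $r\in R$. For $d\in D_+$, the element $d-\tau(d)e_0$ is a sum of commutators.*

*Proof.* The first two assertions follow directly from the definition. An element $\gamma\ne1$ has no eigenvalue $1$ on linear forms. If $z$ is an eigenvector with eigenvalue $\zeta$, then $[z,a\gamma]=(1-\zeta)za\gamma$. Thus $\mathbb C[x,y]_+\gamma\subset[D,D]$.

For $a\in\mathbb C[x,y]_+$, averaging over conjugates gives $a\equiv\tau(a)/|\Gamma|$ modulo commutators. By the previous paragraph, $\tau(a)/|\Gamma|\equiv\tau(a)e_0$. ∎

Let $Q^+$ be obtained from $Q$ by adding a vertex $\infty$ and an arrow $u:\infty\to0$.

**Lemma 2.3.**

1. *On the scheme $\mu^{-1}_{\epsilon_\infty+n\delta}(0)$ we have $u^*qu=0$ for all $q\in e_0\mathbb C\overline Qe_0$.*
2. *There are isomorphisms of schemes $N_{Q^+}(\epsilon_\infty+n\delta)\cong N_Q(n\delta)\cong\operatorname{Sym}^n(\mathbb C^2/\Gamma)$. The nonzero points of $N_Q(\delta)=\mathbb C^2/\Gamma$ are simple representations.*

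*Proof.* (1) This is the usual ADHM computation; compare [Nk, Chapter 2]. After rescaling $u$, the equations read $[x,y]+uu^*=0$ on $V$, where $u\in V^\Gamma$ and $u^*\in(V^*)^\Gamma$.

We show that $u^*qu=0$ for every word $q$ in $x,y$, by induction on its length $d$. We have
$$u^*q_1[x,y]q_2u=-(u^*q_1u)(u^*q_2u),$$
so by induction $u^*qu$ does not depend on the order of the letters of $q$. For $z=x+ty$,
$$u^*z^du=-\operatorname{tr}(z^d[z,y])=0 .$$
The coefficient of $t^b$ is $\binom db u^*x^{d-b}y^bu$, which therefore vanishes.

(2) Let $A$ be the coordinate ring of $N_{Q^+}(\epsilon_\infty+n\delta)$. It is generated by traces of closed paths. By (1), the paths through $\infty$ contribute nothing.

The computation in (1) also shows that $\operatorname{tr}_V:F\to A$ kills the two-sided ideal generated by $[x,y]$. So it descends to $D$. By Lemma 2.2, $A$ is generated by the elements $t(r)=\operatorname{tr}_V(re_0)$ with $r\in R_+$.

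If $\tilde r_k\in e_0Fe_0$ lifts $r_k$, then $t(r_1\cdots r_m)=\operatorname{tr}_{V_0}(\tilde r_1\cdots\tilde r_m)$. Since $\dim V_0=n$, the trace identity coming from $\bigwedge^{n+1}V_0=0$ writes $t(r_1)\cdots t(r_{n+1})$ as a combination of products of at most $n$ values of $t$. Fix a basis of $R_+$. Then $A$ is spanned by the products
$$t(b_1)\cdots t(b_m),\qquad 0\le m\le n,\tag{2.1}$$
indexed by multisets of basis elements.

For $z\in\mathbb C^2$, let a polynomial $a$ act on functions on $\Gamma$ as multiplication by $\gamma\mapsto a(\gamma z)$. This defines a $D$-module, which is simple when $z\ne0$. Direct sums of $n$ such modules give homomorphisms
$$A\twoheadrightarrow\mathbb C[N_Q(n\delta)]\to(R^{\otimes n})^{S_n},\qquad t(r)\mapsto\sum_{k=1}^n r(z_k).$$
The image of (2.1) is a nonzero multiple of the symmetrization of $b_1\otimes\dots\otimes b_m\otimes1^{\otimes(n-m)}$, plus tensors with more than $n-m$ factors equal to $1$. These images form a basis of $(R^{\otimes n})^{S_n}$. Hence both homomorphisms are isomorphisms. ∎

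### 2.4. Proof of Theorem A

For schemes of finite type, reducedness and normality can be checked on completed local rings. By (Q2), it is enough to prove that each $N_Q(\alpha)$ is reduced. We use induction on $\sum\alpha_i$, over all quivers.

We may assume that all $\alpha_i>0$. If $Q$ is disconnected, then $N_Q(\alpha)$ is a product of smaller quiver schemes and we are done. If $(\alpha,\epsilon_i)>0$ for some $i$, we are done by Lemma 2.1. Otherwise (Q1) applies. Case (0) is immediate, and case (I) is Lemma 2.3.

In cases (II) and (III), orient the connecting arrow as $u:j\to k$. Since $\alpha_j=1$,
$$\sum_{i\in J}\operatorname{tr}\mu_i=-u^*u .$$
So the scalar $u^*u$ lies in the ideal of $\mu_\alpha^{-1}(0)$. We may add it to the equations and delete it from $\mu_j$.

Let $K^+$ be the quiver $Q|_K$ with an added vertex $\infty$ and an arrow $u:\infty\to k$. We have shown that, as schemes,
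$$\mu_\alpha^{-1}(0)=\mu^{-1}_{\alpha|_J}(0)\times\mu^{-1}_{\epsilon_\infty+\alpha|_K}(0).$$
The group $G_{\alpha|_K}$ acts only on the second factor. The group $G_{\alpha|_J}$ acts on that factor by rescaling $u$ and $u^*$ inversely, as do the scalars in $G_{\alpha|_K}$. Taking $G_{\alpha|_K}$-invariants first therefore gives
$$N_Q(\alpha)\cong N_{Q|_J}(\alpha|_J)\times N_{K^+}(\epsilon_\infty+\alpha|_K).$$
The first factor is reduced by induction. In case (III) the second is reduced by Lemma 2.3.

In case (II), both $u$ and $u^*$ are scalars, so
$$\mu^{-1}_{\epsilon_\infty+\alpha|_K}(0)=\operatorname{Spec}\big(\mathbb C[u,u^*]/(uu^*)\big)\times\mu^{-1}_{\alpha|_K}(0).$$
The only functions of $u,u^*$ invariant under the scalars in $G_{\alpha|_K}$ are the constants. Thus $N_{K^+}(\epsilon_\infty+\alpha|_K)\cong N_{Q|_K}(\alpha|_K)$, which is reduced by induction. ∎

## 3. Moduli spaces on K3 surfaces

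Unless stated otherwise, objects in this section lie in the finite length abelian category $\mathcal P(\phi)$. The closed points of $M(v)$ correspond to polystable objects.

### 3.1. Quoted results

Let $E=\bigoplus E_i^{\oplus\alpha_i}$ be polystable, with the $E_i$ stable and pairwise non-isomorphic. Its *Ext-quiver* is a quiver $Q$ whose double has $\dim\operatorname{Ext}^1(E_i,E_j)$ arrows from $i$ to $j$. Thus
$$(\epsilon_i,\epsilon_j)=-\langle v(E_i),v(E_j)\rangle .$$

**(L)** The pointed spaces $(M(v),E)$ and $(N_Q(\alpha),0)$ have a common étale neighbourhood, compatibly with the moduli stacks. In particular, stable objects correspond to simple representations. See [Da, §5] and [AS].

Given $v\ne0$, choose a $v$-generic stability condition $\sigma'$ in a chamber whose closure contains $\sigma$. For objects of class $v$, $\sigma$-stability implies $\sigma'$-stability, and $\sigma'$-semistability implies $\sigma$-semistability. We obtain a morphism
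$$\pi:M'(v):=M_{\sigma'}(v)\to M(v),$$
which is an isomorphism over the stable locus of $M(v)$. Write $v=mv_0$ with $v_0$ primitive and $m>0$. The following facts are in [BM1, §§6–7] and [BM2, §2], except where another source is given.

**(G1)** If $v_0^2\ge-2$, then $M'(v)$ is nonempty.

**(G2)** Let $v_0^2=0$. Then $M'(v_0)$ is a smooth projective K3 surface, and for $m\ge2$ there is no $\sigma'$-stable object of class $v$. If $v_0$ has pairing $1$ with some algebraic class, then $M'(v_0)$ has a universal family, and this family induces an equivalence $D^b(M'(v_0))\cong D^b(X)$.

**(G3)** Let $v_0^2>0$. Then $M'(v)$ is an irreducible, $\mathbb Q$-factorial, projective symplectic variety of dimension $v^2+2$. It is smooth if $m=1$. It has a projective symplectic resolution if $(m,v_0^2)=(2,2)$ [LS, MZ]. In all other cases it is singular with terminal singularities [KLS].

**(G4)** Let $v$ be primitive with $v^2\ge0$. There is a nef and big class $L_\sigma\in N^1(M'(v))_{\mathbb R}$ that vanishes on exactly the curves contracted by $\pi$.

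In (G4), everything except bigness is the Positivity Lemma [BM1, Theorem 4.1]. Bigness holds as in [BM1, Theorem 1.4]: the class $L_\sigma$ is the image, under the Mukai isometry, of a nonzero multiple of the vector representing $\operatorname{Im}\ell$, and that vector has positive square.

By (L) and Theorem A, **every $M(v)$ is normal**. By Zariski's main theorem, a bijective morphism from a reduced proper algebraic space to $M(v)$ is therefore an isomorphism.

### 3.2. Reduction to nef classes

The real and imaginary parts of $\ell$ span a positive definite plane in $H^*_{\rm alg}(X,\mathbb R)$, which has signature $(2,\rho)$ [Br, Theorem 1.1]. Hence $\Lambda$ lies in the space $\ker(\operatorname{Im}\ell)$, which has signature $(1,\rho)$. On this space $\ell=\langle h,-\rangle$ for some $h$ with $h^2>0$. This has two consequences.

**(H1)** If $a,b\in\Lambda$ have non-negative squares and $\ell(a),\ell(b)>0$, then $\langle a,b\rangle\ge\sqrt{a^2b^2}$. The pairing vanishes only if $a$ and $b$ are isotropic and proportional.

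**(H2)** Only finitely many $u\in\Delta^+$ have $\ell(u)$ below a given bound. For any norm there is a constant $C$ with $\|u\|\le C\ell(u)$ for all $u\in\Delta^+$.

The first is the Hodge index inequality. The second follows from $u^2\ge-2$ by splitting $u$ along $\mathbb Rh\oplus h^\perp$.

The class of a stable object lies in $\Delta^+$. By (G1), every element of $\Delta^+$ is the class of a semistable object. Hence $M(v)\ne\emptyset$ exactly when $v$ is effective. Note also that non-isomorphic stable objects $S,T$ satisfy
$$\langle v(S),v(T)\rangle=\dim\operatorname{Ext}^1(S,T)\ge0 .\tag{3.1}$$

**Lemma 3.1.** *An effective class that is not nef pairs negatively with some simple root. If $v$ is effective and $s$ is a simple root with $\langle v,s\rangle<0$, then $v-s$ is effective and $M(v-s)\cong M(v)$.*

*Proof.* Suppose that $v$ is effective, $S$ is stable, and $\langle v,v(S)\rangle<0$. By (3.1), $S$ is a summand of every polystable object of class $v$, and $v(S)^2=-2$. Applying this to the class $v(S)$ itself shows that $S$ is the only polystable object of its class. So $v(S)$ is a simple root.

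If $v$ is not nef, such an $S$ exists, because every element of $\Delta^+$ is a sum of classes of stable objects. This proves the first assertion.

Conversely, a semistable object $S$ whose class is a simple root $s$ must be stable. If $\langle v,s\rangle<0$, the first paragraph shows that the morphism $M(v-s)\to M(v)$, $E\mapsto E\oplus S$, is bijective. It is therefore an isomorphism. ∎

By (H2), the process in Theorem B terminates. It ends in a nef class $w$, and $M(w)\cong M(v)$.

To see that $w$ is unique, let $w'$ be any nef class with $v-w'$ effective. If $\langle v,s\rangle<0$ for a simple root $s$, then $\langle v-w',s\rangle<0$. So $v-s-w'$ is effective by Lemma 3.1. By induction $w-w'$ is effective. Applying this in both directions to two outcomes of the process shows that they agree.

A nef class has $w^2\ge0$, so (a)–(d) exhaust the possibilities. Case (a) is clear. If $w$ is nef, then the Ext-quiver of any polystable object $\bigoplus E_i^{\oplus\alpha_i}$ of class $w$ satisfies
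$$(\alpha,\epsilon_i)=-\langle w,v(E_i)\rangle\le0\quad\text{for all }i.\tag{3.2}$$

### 3.3. Case (b)

**Lemma 3.2.** *Let $f$ be nef, primitive and isotropic, and let $E=\bigoplus E_i^{\oplus\alpha_i}$ be polystable of class $nf$. Each connected component of its Ext-quiver is extended Dynkin. On each component, $\alpha$ is a multiple of $\delta$, and $\sum_i\delta_iv(E_i)=f$.*

*Proof.* Since $(\alpha,\alpha)=0$, equality holds in (3.2) for every $i$. A connected quiver with a positive vector in the radical of its form is extended Dynkin, and that vector is a multiple of $\delta$.

Fix a component, and put $E_\delta=\bigoplus E_i^{\oplus\delta_i}$, summing over that component. The class of $E_\delta$ is isotropic and orthogonal to $f$. By (H1) it equals $kf$ for some $k\geq1$. By (L) and Lemma 2.3(2), there are $\sigma$-stable objects near $E_\delta$. They are $\sigma'$-stable, so (G2) gives $k=1$. ∎

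For $n=1$, the Ext-quiver is therefore connected and $\alpha=\delta$. By (L) and Lemma 2.3, $M(f)$ is a surface with at most Du Val singularities, and its stable locus is dense. Thus $\pi:M'(f)\to M(f)$ is surjective and birational, and its source is a K3 surface.

For general $n$, Lemma 3.2 writes $E$ as a direct sum of $n$ polystable objects of class $f$. This decomposition is unique. Indeed, a summand of class $f$ has an extended Dynkin Ext-quiver, which must be a whole component of the Ext-quiver of $E$. So the direct sum morphism $\operatorname{Sym}^nM(f)\to M(nf)$ is bijective, hence an isomorphism.

### 3.4. Case (c)

An isotropic class $f\in\Lambda$ with $\langle w,f\rangle=1$ is primitive, and it lies in $\Delta^+$ by (H1). Choose one with $\ell(f)$ minimal.

*Step 1: $f$ is nef.* Otherwise $\langle f,s\rangle=-k<0$ for some simple root $s$. The class $f'=f-ks$ is isotropic. Since $\langle f,f'\rangle=k^2>0$, it lies in the same half of the light cone as $f$. Therefore
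$$0<\langle w,f'\rangle=1-k\langle w,s\rangle\le1 .$$
Since $\ell(f')<\ell(f)$, this contradicts the choice of $f$.

Let $E$ be any polystable object of class $w$. Since $f$ is nef and $\langle w,f\rangle=1$, we can write $E=S\oplus E'$. Here $S$ is stable, its class $s$ satisfies $\langle s,f\rangle=1$, and every stable summand of $E'$ has class orthogonal to $f$.

*Step 2: $s^2=-2$.* We use a standard Fourier–Mukai argument. By (G2), the K3 surface $Y=M'(f)$ has a universal family $(F_y)_{y\in Y}$, which induces an equivalence $\Phi:D^b(Y)\to D^b(X)$.

The Jordan–Hölder factors of $F_y$ have classes orthogonal to $f$, so $S$ is not among them. Thus $\operatorname{Hom}(S,F_y)=\operatorname{Hom}(F_y,S)=0$. By Serre duality and Riemann–Roch, $\operatorname{Ext}^*(S,F_y)$ is one-dimensional and concentrated in degree $1$, for every $y$. Hence $\Phi^{-1}(S)$ is a shifted line bundle on $Y$, and $s^2=-2$. As in Lemma 3.1, $s$ is a simple root and $S$ is the only polystable object of class $s$.

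*Step 3: $v(E')$ is a multiple of $f$.* If $T$ is a stable summand of $E'$, then $kf-v(T)\in\Delta^+$ for $k\gg0$. So $E'$ is a summand of a polystable object whose class is a multiple of $f$.

Consider one component of the Ext-quiver of that object. Let $T_i$ be its vertices and $t_i=v(T_i)$. By Lemma 3.2 the component is extended Dynkin and $\sum\delta_it_i=f$. Let $\beta_i\ge0$ be the multiplicity of $T_i$ in $E'$.

The integers $\langle w,t_i\rangle$ are non-negative because $w$ is nef. The integers $\langle s,t_i\rangle$ are non-negative by (3.1). Each family has $\delta$-weighted sum $1$. So the first family equals $1$ at one extending vertex $a$ and vanishes elsewhere, and the second does the same at an extending vertex $b$. Since $v(E')=w-s$,
$$(\beta,\epsilon_i)=\langle s,t_i\rangle-\langle w,t_i\rangle .$$

Suppose $a\ne b$. The vector $\gamma=\beta_b\delta-\beta$ lies in the root lattice of the Dynkin diagram obtained by deleting $b$. It has $(\gamma,\epsilon_a)=1$, and $(\gamma,\epsilon_i)=0$ for $i\ne a,b$. Thus $\gamma$ is the fundamental weight at $a$. This weight is minuscule because $\delta_a=1$, and a nonzero minuscule weight never lies in the root lattice. This is a contradiction; compare [CB1, Lemma 8.8].

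Hence $a=b$, so $\beta$ is a multiple of $\delta$. Summing over the components gives $v(E')=nf$ for some $n$.

*Conclusion.* We have $w=s+nf$ and $w^2=2n-2$. So $n$, $s$ and $S$ do not depend on $E$. The morphism $M(nf)\to M(w)$, $E'\mapsto S\oplus E'$, is therefore bijective, hence an isomorphism. Now apply case (b).

### 3.5. Case (d)

Let $E$ be polystable of class $w$, with Ext-quiver $Q$ and multiplicity vector $\alpha$. A partition $I=J\sqcup K$ into nonempty sets gives a decomposition $w=a+b$ into nonzero effective classes. Since $w$ is nef,
$$a^2\ge-\langle a,b\rangle,\qquad b^2\ge-\langle a,b\rangle .\tag{3.3}$$

If $Q$ were disconnected, we could take $\langle a,b\rangle=0$. Then (3.3) and (H1) would give $w^2=0$. So $Q$ is connected, and (Q1) applies by (3.2). We exclude three of its four cases.

- In case (I), $w^2=0$.
- In case (II), $\langle a,b\rangle=1$. The lattice is even, so (3.3) gives $a^2,b^2\ge0$. By (H1), $a^2b^2\le1$, so one of the two classes is isotropic. That class has pairing $1$ with $w$.
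- In case (III), the class $\sum_{i\in K}\delta_iv(E_i)$ is isotropic and has pairing $1$ with $w$.

Thus case (0) holds. By (L), $E$ lies in the closure of the stable locus.

The stable locus is therefore dense in $M(w)$. It is also open in the irreducible variety $M'(w)$. Hence $M(w)$ is irreducible of dimension $w^2+2$, and $\pi:M'(w)\to M(w)$ is surjective and birational.

This proves the classification and irreducibility in all cases. The criterion for the existence of stable objects follows from the classification and the proof of Lemma 3.1.

### 3.6. Projectivity

It is enough to treat nef primitive isotropic classes and classes of type (d).

First let $w$ be primitive. The variety $M'(w)$ is smooth with trivial canonical class. By (G4) and the base point free theorem for real divisors [BCHM, Theorem 3.9.1], the class $L_\sigma$ defines a birational morphism $g:M'(w)\to Y$ onto a normal projective variety.

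The morphisms $g$ and $\pi$ contract the same curves. Both have connected projective fibres, so they have the same fibres. The image of $(g,\pi)$ is therefore finite and birational over both $Y$ and $M(w)$. Both are normal, so $M(w)\cong Y$.

Now let $w$ be any class of type (d). If $\Lambda$ has rank one, then $\sigma$ is $w$-generic and (G3) applies. Otherwise we reduce to the primitive case as follows.

Since $w^2>0$, the lattice $\Lambda$ is nondegenerate and hyperbolic. The orthogonal projection $h'$ of $h$ to $\Lambda_{\mathbb R}$ has positive square and represents $\ell$ on $\Lambda$. By (H2), there is an open cone $\mathcal C\subset\Lambda_{\mathbb R}$ around $h'$ whose elements have positive square, have positive $\ell$, and pair positively with all of $\Delta^+$.

Choose a primitive $x\in\mathcal C\cap\Lambda$, and choose $y$ so that $x,y$ are part of a basis of $\Lambda$. For $k\gg0$ the class $v'=kx+y$ is primitive, and both $v'$ and $v'-w$ lie in $\mathcal C$. So both are nef. For every isotropic $f\in\Delta^+$,
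$$\langle v',f\rangle=\langle w,f\rangle+\langle v'-w,f\rangle\ge2 .$$
Hence $v'$ is primitive of type (d), and $M(v')$ is projective.

Adding a fixed polystable object of class $v'-w$ gives a morphism $M(w)\to M(v')$. It is proper and injective, hence finite. So $M(w)$ is projective.

### 3.7. Symplectic resolutions

In cases (b) and (c), $\operatorname{Hilb}^n(M'(f))\to\operatorname{Sym}^nM(f)$ is a projective symplectic resolution.

In case (d), $\pi$ is an isomorphism over an open subset of $M(w)$ whose complement has codimension at least two. So the symplectic form of $M'(w)$ induces one on the smooth locus of $M(w)$. This form extends to a resolution of $M'(w)$, which is also a resolution of $M(w)$. Thus $M(w)$ has symplectic singularities and $\pi$ is crepant.

Write $w=mw_0$ with $w_0$ primitive. If $m=1$ or $(m,w_0^2)=(2,2)$, then (G3) gives a projective symplectic resolution. Otherwise $\pi$ is a singular $\mathbb Q$-factorial terminalization. Namikawa proved that if one $\mathbb Q$-factorial terminalization of a projective symplectic variety is smooth, then all are [Nm, Corollary 1]. So $M(w)$ has no projective symplectic resolution. This completes the proof of Theorem B. ∎

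## 4. Hilbert schemes of Du Val surfaces

Keep the notation of §2.3, with $\Gamma\ne1$. Let $\operatorname{Rep}_n(R)$ be the scheme of algebra homomorphisms $R\to\operatorname{Mat}_n$, and let $\rho$ be the universal homomorphism. For a dimension vector $\beta$ with $\beta_0=n$, put
$$G'_\beta=\prod_{i\ne0}\mathrm{GL}_{\beta_i},\qquad A_\beta=\mathbb C[\mu_\beta^{-1}(0)]^{G'_\beta}.$$
The action of $R=e_0\Pi e_0$ on $V_0=\mathbb C^n$ defines a homomorphism
$$\varphi:\mathbb C[\operatorname{Rep}_n(R)]\to A_{n\delta}.$$
Surjectivity in the next proposition is essentially contained in [CY]. Injectivity is the new point.

**Proposition 4.1.** *The map $\varphi$ is an isomorphism.*

*Proof.* *Step 1: for every $\beta\ge n\delta$ with $\beta_0=n$, adding vertex simples induces an isomorphism $A_\beta\cong A_{n\delta}$.*

Suppose $\gamma=\beta-n\delta$ is nonzero. It is supported on a Dynkin diagram, so $(\gamma,\gamma)>0$. Hence some $i\neq0$ has $\gamma_i>0$ and $(\beta,\epsilon_i)=(\gamma,\epsilon_i)>0$. Lemma 2.1 gives $A_\beta\cong A_{\beta-\epsilon_i}$. Since $\beta-\epsilon_i\ge n\delta$, we conclude by induction.

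*Step 2: a presentation of $A_{n\delta}$.* Let $B$ be the polynomial ring on the following symbols, graded by path length:

- $p_{ab}$ for $1\le a,b\le n$, where $p$ is a nontrivial path in $\overline Q$ from $0$ to $0$ with no intermediate visit to $0$;
- $t_c$, where $c$ is a nontrivial closed path avoiding $0$, taken up to rotation.

Every path from $0$ to $0$ factors uniquely into paths of the first kind. Multiplying the matrices $(p_{ab})$ therefore defines a matrix $[q]\in\operatorname{Mat}_n(B)$ for each $q\in e_0\mathbb C\overline Qe_0$.

For a nontrivial closed path $c$, define $\operatorname{Tr}c\in B$ as follows. If $c$ avoids $0$, it is $t_c$. Otherwise, rotate $c$ to start at $0$ and take the trace of its matrix. Extend $\operatorname{Tr}$ linearly.

Let $J\subset B$ be the homogeneous ideal generated by:

- the entries of $[q\mu_iq']$, for paths $q'$ from $0$ to $i$ and $q$ from $i$ to $0$;
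- the elements $\operatorname{Tr}(c\mu_i)$, for closed paths $c$ at $i$.

Here $i$ ranges over all vertices, and trivial paths are allowed.

There is an evaluation map
$$\operatorname{ev}_\beta:B\to\mathbb C[\operatorname{Rep}(\overline Q,\beta)]^{G'_\beta}.$$
Classical invariant theory gives three facts about it.

(i) *It is surjective.* This is the first fundamental theorem, in the form of [Lu, Theorem 1.3].

(ii) *The $G'_\beta$-invariant part of the ideal of $\mu_\beta^{-1}(0)$ is $\operatorname{ev}_\beta(J)$.* To see this, add a loop $z_i$ at each vertex. By reductivity, an invariant element of the ideal is obtained by substituting $z_i=\mu_i$ into an invariant of the enlarged quiver that is linear in $(z_i)$. Now apply (i) to the enlarged quiver. See also [CY, §2].

(iii) *If $\beta_i\ge d$ for all $i\ne0$, then $\operatorname{ev}_\beta$ is injective in degrees at most $d$.* After polarization, an invariant of degree at most $d$ involves $k_i\le d$ copies each of $V_i$ and $V_i^*$. The complete contractions of these copies are linearly independent, because $\mathbb CS_k\to\operatorname{End}(V_i^{\otimes k})$ is injective for $k\le\dim V_i$. Their orbits under permutation of repeated arrows, with the indices at vertex $0$ specified, correspond exactly to the monomials of $B$.

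Consequently $B/J\to A_\beta$ is surjective, and it is bijective in degrees at most $d$ once $\beta_i\ge d$ for all $i\ne0$. The isomorphisms of Step 1 commute with evaluation, since adding vertex simples changes none of the generating functions. Letting $d\to\infty$ gives
$$B/J\cong A_{n\delta}.$$

*Step 3: $\varphi$ is injective.* Define $\psi:B\to\mathbb C[\operatorname{Rep}_n(R)]$ by
$$\psi(p_{ab})=\rho(p)_{ab},\qquad\psi(t_c)=\operatorname{tr}\rho(\tau(c)).$$
Here paths are read in $\Pi\subset D$. This is well defined because $\tau$ kills commutators.

We have $\psi([q])=\rho(q)$ for all $q$. By Lemma 2.2, $\psi(\operatorname{Tr}c)=\operatorname{tr}\rho(\tau(c))$ for every nontrivial closed path $c$, including those through $0$. Since $\mu_i=0$ in $\Pi$, it follows that $\psi(J)=0$. By Step 2, $\psi$ descends to $A_{n\delta}$. By construction $\psi\varphi$ is the identity, so $\varphi$ is injective.

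*Step 4: $\varphi$ is surjective.* The functions $p_{ab}$ lie in its image. On $\mu^{-1}_{n\delta}(0)$, Lemma 2.2 gives
$$t_c=\operatorname{tr}_V(c)=\operatorname{tr}_V(\tau(c)e_0)=\varphi\big(\operatorname{tr}\rho(\tau(c))\big).$$
These functions together generate $A_{n\delta}$. ∎

**Proof of Theorem C.** Let $U\subset\operatorname{Rep}_n(R)\times\mathbb C^n$ be the open subscheme on which the vector generates the module. Then $U\to\operatorname{Hilb}^n(\mathbb C^2/\Gamma)$ is the frame bundle of the tautological vector bundle, so it is a principal $\mathrm{GL}_n$-bundle.

As in [CGGS, CY], consider $Q^+$ with dimension vector $\epsilon_\infty+n\delta$. Take $\theta_\infty=-n$, $\theta_0=1$, and $\theta_i=0$ at the other vertices. A representation is $\theta$-semistable exactly when the subrepresentation generated by $V_\infty$ contains $V_0$. By Lemma 2.3(1), this means that the vectors $qu$, for $q\in e_0\mathbb C\overline Qe_0$, span $V_0$.

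On the semistable open subscheme these vectors generate $\mathcal O\otimes V_0$. The identities $u^*qu=0$ then force $u^*=0$ as a scheme-theoretic equation. So the semistable locus is the preimage of $U$ under
$$\mu^{-1}_{n\delta}(0)\times\mathbb C^n\to\operatorname{Rep}_n(R)\times\mathbb C^n .$$
By Proposition 4.1, its quotient by $G'_{n\delta}$ is $U$. The factor $\mathrm{GL}(V_\infty)$ may be omitted from the group, because the diagonal scalars act trivially. Dividing by $\mathrm{GL}_n$ gives an isomorphism of schemes
$$\mu^{-1}_{\epsilon_\infty+n\delta}(0)/\!/_\theta\,G_{\epsilon_\infty+n\delta}\ \cong\ \operatorname{Hilb}^n(\mathbb C^2/\Gamma).$$
By Theorem A this scheme is reduced and normal. For $\Gamma=1$ the Hilbert scheme is smooth, by Fogarty's theorem.

Finally, let $S$ have Du Val singularities. The deformations of a finite subscheme of $S$ split over the points of its support, and they depend only on the completed local rings of $S$ at those points. Hence every completed local ring of $\operatorname{Hilb}^n(S)$ at a closed point is a completed local ring of some product $\prod_k\operatorname{Hilb}^{n_k}(\mathbb C^2/\Gamma_k)$. So $\operatorname{Hilb}^n(S)$ is reduced and normal.

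The remaining assertions hold for the underlying reduced scheme by [CY, Theorem 1.1]. They therefore hold for $\operatorname{Hilb}^n(S)$ itself. ∎
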